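# Hodge filtrations for complex groups and the Schmid–Vilonen conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a connected complex reductive group, regarded as a real group. For every irreducible Harish-Chandra module with real infinitesimal character, we describe the Hodge filtration on each $K$-multiplicity space explicitly. We relate it to hyperbolic localization on the affine Grassmannian of the dual group. For generic principal series of $\mathrm{GL}(n,\mathbb C)$, the graded multiplicities are Schur coefficients of LLT polynomials. We then prove the conjecture of Schmid and Vilonen for $G$ at every rational infinitesimal character: the polarization is nondegenerate on each step of the Hodge filtration, with alternating signs.

## 1. Introduction

### 1.1. The Kostant setting

Let $G$ be a connected complex reductive group, viewed as a real group. Its complexified symmetric pair is $(G\times G,G)$, so the $K$-types are the irreducible rational representations $V$ of $G$. The graded multiplicity of $V$ in Kostant's harmonic polynomials is a $q$-analogue of its zero weight multiplicity [Hes]. It is also a local intersection cohomology Poincaré polynomial on the affine Grassmannian of the dual group [Lus].

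Frohmader [Fro] gives tableau formulas for such polynomials for $\mathrm{GL}(n,\mathbb R)$, $\mathrm{GL}(n,\mathbb C)$ and $\mathrm{GL}(n,\mathbb H)$. His motivation is the Hodge filtration, which recovers the grading on the harmonics for the tempered spherical principal series of a split group [DV3, Theorem 1.10]. He asks what happens to Hodge-graded multiplicities when the continuous parameter moves. We answer this question for complex groups, and apply the answer to the central conjecture about Hodge filtrations.

### 1.2. The Schmid–Vilonen conjecture

An irreducible Harish-Chandra module $J$ with real infinitesimal character is the space of global sections of a twisted Hodge module on a flag variety, with dominant twist. It inherits a Hodge filtration $F_\bullet J$, which begins at the codimension $c$ of the support. Integrating the polarization gives a Hermitian form on $J$, invariant under the compact real form.

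**Conjecture 1.1** (Schmid–Vilonen [SV]). *This form is $(-1)^i$-definite on $F_{c+i}J\cap(F_{c+i-1}J)^\perp$ for every $i$.*

In other words, $J$ carries a polarized Hodge structure. Davis and Vilonen proved the conjecture for tempered modules [DV2]. For arbitrary modules they proved the identity of characters that it predicts, and deduced a unitarity criterion [DV3, Theorems 1.8 and 1.9]. That identity does not show that the form is nondegenerate on any $F_pJ$. To our knowledge, this has remained open. Our main result is the following.

**Theorem 1.2** (Theorem 6.2 below). *Conjecture 1.1 holds for every irreducible Harish-Chandra module of a connected complex reductive group with rational infinitesimal character.*

Rationality is used to obtain an algebraic one-parameter subgroup. We do not prove the conjecture at irrational parameters, or for real groups that are not complex.

### 1.3. The filtration and its graded multiplicities

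Write $M(\lambda)$ for the Verma module of highest weight $\lambda-\rho$ and $L(\lambda)$ for its simple quotient. The module $J$ is a quotient of a standard module $I=I(\lambda,\mu)$, where $\mu$ is integral and $\lambda+\mu$ is dominant. The multiplicity space $(V\otimes I)^G$ consists of the singular vectors of weight $\lambda+\mu-\rho$ in $V\otimes M(\lambda)$.

For generic $y$ and $v$ in the weight space $V_\mu$, there is a unique singular vector $u_v(y)\in V\otimes M(y)$ whose coefficient at the highest weight vector of $M(y)$ is $v$. It depends rationally on $y$. We allow $v$ to depend polynomially on $y$.

**Theorem 1.3** (Theorem 5.1 below). *For every real $\lambda$, the space $(V\otimes F_{c+i}I)^G$ consists of the values $u_v(\lambda)$, where $v$ has degree at most $i$ and $u_v$ has no pole along any hyperplane*
$$\langle y,\alpha^\vee\rangle=n,\qquad \alpha>0,\quad n\ge\langle\lambda,\alpha^\vee\rangle .$$
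*The Hodge filtration of $J$ is the image of that of $I$.*

We identify this module of polynomials with the equivariant cohomology of a slice in the affine Grassmannian, with supports in a set determined by $\lambda$. This gives a formula for the graded multiplicities of $I$ and $J$ (Theorem 6.1). For $\mathrm{GL}(n,\mathbb C)$ and generic $\lambda$, they are Schur coefficients of vertical-strip LLT polynomials, and every such polynomial occurs (Corollary 6.3). A tableau statistic for all continuous parameters would therefore be a Schur expansion rule for these polynomials.

### 1.4. Earlier work

Our link with the affine Grassmannian is a theorem of Bezrukavnikov and Finkelberg [BF]. Ginzburg and Riche [GR] identified equivariant costalks with singular vectors. Braverman and Finkelberg [BrF] related hyperbolic stalks to intertwining operators.

For a contracting action, Theorem 4.1 is the local Hodge theory of Bernstein–Lunts [BL] and Williamson [Wil]. We adapt their idea of dividing by $\mathbb C^\times$ to actions with weights of both signs. Hyperbolic localization [Bra] was used for LLT positivity by Grojnowski and Haiman [GH], and with a varying cocharacter by Patimo [Pat].

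The description of Hodge filtrations through the $V$-filtration comes from [Sai, MP, DY]. Davis and Mason-Brown [DM] study Hodge filtrations through an action of the affine Hecke algebra.

### 1.5. Outline

The proof has four steps.

1. Study lattices of singular vectors in codimension one (Section 2).
2. Identify these lattices, and the Shapovalov form, with topological objects (Section 3).
3. Prove Hodge–Riemann relations for hyperbolic localization (Section 4).
4. Show that the grading of the lattice induces the Hodge filtration (Section 5).

Section 6 combines them.

## 2. Representation theory preliminaries

Fix a Borel subgroup $B=TN$, with positive roots those of $N$, and put $\mathcal B=G/B$. A real weight is *dominant* if it pairs nonnegatively with every positive coroot. Give $V$ an inner product invariant under the compact form $G_c$. The *Shapovalov form* on $V\otimes M(\lambda)$ is the product of this inner product with the contravariant Hermitian form on $M(\lambda)$.

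### 2.1. Harish-Chandra modules

Write $J=\Gamma(\mathcal B\times\mathcal B,\mathcal M)\neq0$, where $\mathcal M$ is an irreducible $G$-equivariant Hodge module with dominant twist. Its restriction to the fibre over the base point is a $B$-equivariant Hodge module $\mathcal N$ on $\mathcal B$. This is an intermediate extension from a Schubert cell $O$ of codimension $c$. Let $\mathcal M_!$ and $\mathcal N_!$ be the corresponding $!$-extensions, and put $I=\Gamma(\mathcal M_!)$.

Localization theory gives $\Gamma(\mathcal N_!)=M(\lambda)$ and $\Gamma(\mathcal N)=L(\lambda)$ for some real $\lambda$. By Frobenius reciprocity,
$$
\begin{aligned}
(V\otimes I)^G&=\operatorname{Hom}_{\mathfrak g}(M(\lambda+\mu),V\otimes M(\lambda)),\\
(V\otimes J)^G&=\operatorname{Hom}_{\mathfrak g}(M(\lambda+\mu),V\otimes L(\lambda)).
\end{aligned}\tag{2.1}
$$
Here $\mu$ is a character of $T$, and the twist $\lambda+\mu$ on the first factor is dominant. Moreover,
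$$\langle\lambda+\mu,\alpha^\vee\rangle>0\quad\text{whenever }\alpha>0\text{ and }\langle\mu,\alpha^\vee\rangle<0.\tag{2.2}$$
Otherwise some simple root would violate (2.2). Then $L(\lambda)$ would be integrable for the corresponding $\mathfrak{sl}_2$, while a singular vector in (2.1) would have weight $-1$ for it. This would force $J=0$.

We use two results of Davis and Vilonen.

**Theorem 2.1.**

1. [DV3, Theorem 1.3] *If $\mathcal M'$ is a twisted mixed Hodge module on a flag variety with real dominant twist, then $H^j(F_p\mathcal M')=0$ for all $j>0$ and all $p$. Hence global sections are filtered exact.*
2. [DV1, §4] *The minimal $K$-type of $J$ lies in $F_cJ$, and the integral of the polarization is positive definite on it.*

Since $M(\lambda+\mu)$ is projective and maximal in its block, $(V\otimes I)^G$ has dimension $\dim V_\mu$. Its quotient by the radical of the Shapovalov form is $(V\otimes J)^G$.

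**Lemma 2.2.** *On $(V\otimes J)^G$, the integral of the polarization is a real multiple of the Shapovalov form. The multiple does not depend on $V$.*

*Proof.* Pair two invariant sections of $V\otimes\mathcal M$ using the polarization and the inner product on $V$. The result is a $G_c$-invariant distribution on $\mathcal B\times\mathcal B$. Since $G_c$ is transitive on the first factor, its integral can be computed on one fibre. Integration on that fibre gives a $\operatorname{Lie}(G_c)$-invariant Hermitian form on $L(\lambda)$, and such a form is unique up to a real scalar. ∎

### 2.2. Lattices of singular vectors

Let $S=\mathbb C[y,\hbar]$ be the graded ring of polynomial functions on $\mathfrak t^*\oplus\mathbb C$, with fraction field $\mathbb F$. Fix $V$ and a weight $\mu$ of $V$, and put $x=y+\hbar\mu$. A *lattice* is a finitely generated graded reflexive $S$-submodule spanning $V_\mu\otimes\mathbb F$. It is determined by its localizations at the primes of height one.

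Let $\mathbb M$ be the Rees module of the universal Verma module, with highest weight $y-\hbar\rho$. It has a PBW basis over $S$, in which a monomial of length $j$ has degree $j$. Let $C$ be the module of $N$-invariant vectors of $T$-weight $\mu$ in $V\otimes\mathbb M$. Taking the coefficient at the highest weight vector embeds $C$ as a lattice in
$$C'=V_\mu\otimes S.$$

For regular $y$, the fibre of $\mathbb M/\hbar\mathbb M$ is the coordinate ring of $y+\mathfrak n$. The group $N$ acts simply transitively on this affine space, so
$$\text{an }N\text{-equivariant map }y+\mathfrak n\to V\text{ is determined by its value at one point.}\tag{2.3}$$
In particular, $C=C'$ at the prime $(\hbar)$.

Let $Q(v,v')$ be the Shapovalov product of $u_v$ and $u_{v'}$, homogenized as a matrix of degree zero in $(y,\hbar)$. It is Hermitian for the conjugation of $\mathbb F$ fixing the real coordinates. Write $C^*$ for the lattice dual to $C$ under $Q$.

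For constant $v$, the coefficient in $u_v(y)$ of a PBW monomial of length $j$ has degree at most $-j$. The product of monomials of lengths $j$ and $j'$ has degree at most $\min(j,j')$. Hence
$$Q\text{ reduces modulo }\hbar\text{ to the inner product on }V_\mu.\tag{2.4}$$

**Definition 2.3.** Let $\Lambda_\lambda$ be the lattice which agrees with $C'$ along the hyperplanes $\langle y,\alpha^\vee\rangle=n\hbar$ with $\alpha>0$ and $0<n<\langle\lambda,\alpha^\vee\rangle$, and with $C$ at all other primes of height one.

Its degree $i$ part, evaluated at $\hbar=1$, is the space of polynomials $v$ in Theorem 1.3.

### 2.3. Computation in codimension one

Let $\mathbb V$ be the functor of Whittaker coinvariants for a nondegenerate character of $\mathfrak n^-$. It is exact on category $\mathcal O$ [Bac] and takes Verma modules to modules of rank one. Put $\mathbb B=\mathbb V(V\otimes\mathbb M)$, with its Kazhdan grading.

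The centre of the enveloping algebra splits $\mathbb B\otimes\mathbb F$ into eigenspaces indexed by the weights of $V$. Sending a singular vector to its class identifies the $\mu$-eigenspace with $V_\mu\otimes\mathbb F$, up to a shift of grading. Let $\Gamma$ be the projection of $\mathbb B$ to this eigenspace.

For $\alpha>0$ and $k\in\mathbb Z$, put $n=k-\langle\mu,\alpha^\vee\rangle$ and
$$a=k\hbar-\langle x,\alpha^\vee\rangle=n\hbar-\langle y,\alpha^\vee\rangle .$$

**Lemma 2.4.** *We have $\mathbb B\cap(V_\mu\otimes\mathbb F)=C$. After localizing at $(a)$, the modules compare as follows.*

| row | signs | $C$ | $C'$ | $C^*$ |
|---|---|---|---|---|
| 1 | $k>0,\ n>0$ | $C$ | $\Gamma$ | $\Gamma$ |
| 2 | $k<0,\ n<0$ | $C$ | $C$ | $\Gamma$ |
| 3 | $k>0,\ n\le0$ | $a\Gamma$ | $a\Gamma$ | $a\Gamma$ |
| 4 | $k<0,\ n=0$ | $a\Gamma$ | $a\Gamma$ | $\Gamma$ |
| 5 | $k<0,\ n>0$ | $a\Gamma$ | $\Gamma$ | $a^{-1}\Gamma$ |
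| 6 | $k=0,\ n>0$ | $\Gamma$ | $a^{-1}\Gamma$ | $a^{-1}\Gamma$ |
| 7 | $k=0,\ n\le0$ | $\Gamma$ | $\Gamma$ | $\Gamma$ |

*At every other prime of height one, apart from $(\hbar)$, all four modules agree.*

*Proof.* Modulo $\hbar$, the map $C\to\mathbb B$ is evaluation at a point of $y+\mathfrak n$. It is injective by (2.3), which proves the first assertion at $(\hbar)$.

At the other primes we may set $\hbar=1$. Away from the hyperplanes $a=0$, deformed category $\mathcal O$ is semisimple and the Shapovalov form is unimodular, so everything agrees. It remains to work over the completed localization at $(a)$.

Let $\mathbb M^\vee$ be the dual of $\mathbb M$ under its Shapovalov form. Put $\mathbf N=V\otimes\mathbb M$ and $\mathbf N^\vee=V\otimes\mathbb M^\vee$. Then $C$ and $C'$ are the singular vectors of weight $x-\rho$ in $\mathbf N$ and $\mathbf N^\vee$. The dual $C^*$ is the isotypic projection of that weight space of $\mathbf N^\vee$ onto the singular vectors.

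We recall the structure of these subgeneric blocks [Soe, Fie]. If $k=0$, the block of $x$ contains one deformed Verma module, which is projective and self-dual. If $k\ne0$, it contains two, $\mathbb M_+$ and $\mathbb M_-$, and $x$ corresponds to the sign of $k$. There is a self-dual projective $P$ with exact sequences
$$0\to\mathbb M_+\to P\to\mathbb M_-\to0,\qquad 0\to\mathbb M_-\to P\to\mathbb M_+^\vee\to0 .$$
The composite $\mathbb M_-\to P\to\mathbb M_-$ is $a$ times a unit. The indecomposable projectives are $\mathbb M_+$ and $P$. The indecomposable tilting modules are $\mathbb M_-$ and $P$.

By exactness, each $\mathbb V(\mathbb M_\pm)$ is saturated in $\mathbb V(P)$, and it has index $a$ in the corresponding projection of $\mathbb V(P)$. This proves the first assertion. It also shows that $\Gamma=a^{-1}C$ on a summand $P$, whereas $\Gamma=C$ on a Verma summand. The projection of the weight space of $P$ onto its singular vectors is $C$ if $k>0$, and $a^{-1}C$ if $k<0$.

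If $n\le0$, then $\mathbf N=\mathbf N^\vee$ is tilting. If $n=0$, it is also projective. This gives rows 2, 3, 4 and 7.

If $n>0$, then $\mathbf N$ is projective. Here $\mathbb M^\vee/\mathbb M=L_-$ is simple and antidominant, while $a^{-1}\mathbb M/\mathbb M^\vee=L_+$ is simple and not antidominant. By Gelfand–Kirillov dimension, $V\otimes L_+$ has no antidominant composition factor. By adjunction, every simple quotient of $V\otimes L_-$ is antidominant.

Thus $\mathbf N^\vee/\mathbf N$ is the smallest submodule of $a^{-1}\mathbf N/\mathbf N$ whose quotient has no antidominant factor. Passing from $\mathbf N$ to $\mathbf N^\vee$ therefore replaces $\mathbb M_+$ by $\mathbb M_+^\vee$ and $P$ by $a^{-1}P$. On a singular block it multiplies by $a^{-1}$. This gives rows 1, 5 and 6. ∎

## 3. The affine Grassmannian

### 3.1. Slices

Let $\mathrm{Gr}$ be the affine Grassmannian of the dual group $\check G$, and $\mathrm{IC}_V$ the perverse sheaf corresponding to $V$. The torus $\mathbb T=\check T\times\mathbb C^\times$, which includes loop rotation, has $H^*_{\mathbb T}(\mathrm{pt})=S$. Characteristic classes give a further action of $\mathbb C[\mathfrak t^*]^W$ on equivariant cohomology. We normalize signs so that, at the fixed point $t^\mu$, it acts by evaluation at $x$.

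**Theorem 3.1** (Bezrukavnikov–Finkelberg [BF]; see also [GR]). *There is an isomorphism $H^*_{\mathbb T}(\mathrm{Gr},\mathrm{IC}_V)\cong\mathbb B$ of graded modules over $S\otimes\mathbb C[\mathfrak t^*]^W$. On $\mathbb B$ the second factor acts through the Harish-Chandra isomorphism.*

By parity vanishing along the Iwahori orbits, global equivariant cohomology surjects onto the stalk at $t^\mu$. Dually, the costalk is saturated in it. So the stalk is $\Gamma$ and, by Lemma 2.4, the costalk is $C$.

Up to a common sign, which we normalize away, the tangent weights of $\mathrm{Gr}$ at $t^\mu$ are
$$k\hbar\quad\text{and}\quad k\hbar-\langle x,\alpha^\vee\rangle=n\hbar-\langle y,\alpha^\vee\rangle,$$
where $k\ge1$ and $\alpha$ is any root. The weights of the second kind with $n\le0$ are tangent to the $\check G[[t]]$-orbit. They account for rows 3–5 of the table.

Let $X$ be the usual transversal slice to this orbit in the support of $\mathrm{IC}_V$, and write $o=t^\mu$. It is an irreducible affine variety of even dimension $d$. A neighbourhood of $o$ in the support is $\mathbb T$-equivariantly the product of $X$ and a vector space with the orbit weights.

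The slice embeds in a representation $E$ of $\mathbb T$, with $o=0$, whose weights are among the remaining tangent weights. Its only $\check T$-fixed point is $o$. Write $\mathrm{IC}$ for its intersection complex, normalized to be perverse.

The equivariant stalk of $\mathrm{IC}$ at $o$ is again $\Gamma$. Let $\Gamma^!$ be its equivariant costalk. Then $C$ is $\Gamma^!$ multiplied by the product of the orbit weights. Verdier duality gives a perfect pairing of $\Gamma^!$ with $\Gamma$. Using the real structure of cohomology, we extend it to a Hermitian form $Q_X$ on $V_\mu\otimes\mathbb F$.

Let $X^-$ be the intersection of $X$ with the sum of the weight spaces of $E$ that are negative at $(y,\hbar)=(\lambda,1)$. Put
$$\mathsf H_\lambda=H^*_{\mathbb T,\,X^-}(X,\mathrm{IC}),$$
the equivariant cohomology with supports in $X^-$.

**Lemma 3.2.** *The module $\mathsf H_\lambda$ is free over $S$, lies in even degrees, and is pure of Hodge–Tate type. The same holds for $\Gamma^!$. At a hyperplane in row 1 with $n<\langle\lambda,\alpha^\vee\rangle$, the module $\mathsf H_\lambda$ agrees with $\Gamma$. At all other primes of height one it agrees with $\Gamma^!$. Outside rows 1 and 2, we have $\Gamma^!=\Gamma$.*

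*Proof.* Perturb $(\lambda,1)$ to a generic rational point with the same negative weights on $E$. Consider the corresponding one-parameter subgroup on a Bott–Samelson resolution of the support of $\mathrm{IC}_V$. Its fixed points are isolated.

The set of points repelled from $o$ is $X^-$ times a vector space. Its preimage in the resolution is paved by Białynicki-Birula cells. Cohomology with supports in this preimage is free, even and Hodge–Tate. By the decomposition theorem it contains a shift of $\mathsf H_\lambda$ as a summand. Using a contracting subgroup instead gives the assertion for $\Gamma^!$.

At a prime of height one, the localization theorem replaces the support by its intersection with the fixed locus of the corresponding subtorus. Outside rows 1 and 2 that fixed locus is $\{o\}$. In rows 1 and 2 it lies in a single weight space of $E$. It is then contained in $X^-$ if that weight is negative at $(\lambda,1)$, and meets $X^-$ only in $o$ otherwise. Since $\lambda+\mu$ is dominant, the negative weights are exactly those stated. ∎

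### 3.2. Comparison of lattices and forms

Only finitely many hyperplanes lie in rows 3–6. Define
$$
\Psi=\frac{\prod_{\text{rows }3,4}a}{\prod_{\text{row }6}a},\qquad
\Xi=\frac{\prod_{\text{row }4}a}{\prod_{\text{row }6}a}
=\prod_{\alpha>0,\ \langle\mu,\alpha^\vee\rangle<0}\frac{\langle y,\alpha^\vee\rangle}{\langle x,\alpha^\vee\rangle}.
$$
The function $\Xi$ has degree zero, and $\Xi(\lambda,1)>0$ by (2.2).

**Proposition 3.3.** *Suppose $\lambda+\mu$ is dominant and (2.2) holds.*

1. *Multiplication by $\Psi$ is an isomorphism $\mathsf H_\lambda\to\Lambda_\lambda$ taking cohomological degree $2i$ to degree $i$. In particular, $\Lambda_\lambda$ is free.*
2. *There is an operator $\Theta$, independent of $\lambda$ and self-adjoint for $Q_X$, such that*
$$Q(\Psi u,\Psi v)=\Xi\,Q_X(\Theta u,v).$$
*It is an automorphism of degree zero of every $\mathsf H_\lambda$.*

*Proof.* In rows 1 and 2, Definition 2.3 and Lemmas 2.4 and 3.2 give $\Lambda_\lambda=\mathsf H_\lambda$. In rows 3–7 we have $\mathsf H_\lambda=\Gamma$, while $\Lambda_\lambda$ equals
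$$a\Gamma,\quad a\Gamma,\quad\Gamma,\quad a^{-1}\Gamma,\quad\Gamma,$$
respectively. Row 5 uses dominance of $\lambda+\mu$, and row 6 uses (2.2). At the remaining primes the lattices agree. Thus $\Lambda_\lambda=\Psi\mathsf H_\lambda$.

Next compute the dual of $\Gamma^!$ under the form $Q(\Psi u,\Psi v)$. The last column of the table shows that it is $a^{-1}\Gamma$ in row 4, $a\Gamma$ in row 6, and $\Gamma$ in the other rows. By (2.4) it is also $\Gamma$ at $(\hbar)$. So $\Xi^{-1}Q(\Psi u,\Psi v)$ puts $\Gamma^!$ and $\Gamma$ in duality, just as $Q_X$ does.

The operator $\Theta$ comparing these two Hermitian forms is therefore a self-adjoint homogeneous automorphism of $\Gamma^!$. It must have degree zero. It also preserves the dual lattice $\Gamma$, and hence every $\mathsf H_\lambda$ by Lemma 3.2.

Finally, $Q_X$ takes classes of degrees $2i$ and $2i'$ to a function of degree $i+i'$. The matrices $Q$, $\Xi$ and $\Theta$ have degree zero. The identity in (2) then forces the normalization of degrees in (1). ∎

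## 4. Hodge–Riemann relations for hyperbolic localization

Assume that $\lambda$ is rational. A positive multiple of $(\lambda,1)$ is then a cocharacter $\mathbb C^\times\to\mathbb T$. Write $H^*_{\mathbb C^\times}(\mathrm{pt})=\mathbb C[z]$. By freeness,
$$\mathsf L=\mathsf H_\lambda\otimes_S\mathbb C[z]=H^*_{\mathbb C^\times,X^-}(X,\mathrm{IC}).$$
The only fixed point of $X^-$ is $o$. Hence $\mathsf L$ agrees with the $\mathbb C^\times$-equivariant costalk in large degrees, and $Q_X$ specializes to a form on $\mathsf L/(z-1)\mathsf L$. Let $\overline{\mathsf L}$ be the quotient by the radical of this form. Let $\overline F_i$ be the image of $\mathsf L^{2i}$ in $\overline{\mathsf L}$.

**Theorem 4.1.** *The form $Q_X$ is $(-1)^{i+d/2}$-definite on $\overline F_i\cap\overline F_{i-1}^{\perp}$.*

We use Saito's relative hard Lefschetz theorem and Hodge–Riemann relations in the following form [Sai, Théorème 5.3.1]; see also [dCM].

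> Let $g:Y\to Y_0$ be projective, with $Y$ irreducible, and let $h$ be relatively ample. For a fibre $\Phi$, let $\mathcal S^j$ be the quotient of $H^j_\Phi(Y,\mathrm{IC}_Y)$ by the annihilator of $H^{-j}_\Phi(Y,\mathrm{IC}_Y)$ under the intersection pairing. Then $h^j:\mathcal S^{-j}\to\mathcal S^j$ is an isomorphism for $j\ge0$. On primitive classes of type $(p,p)$ in $\mathcal S^{-j}$, where $2p=\dim Y-j$, the form $\int h^ju\bar v$ is $(-1)^p$-definite.

Indeed, $\mathcal S^j$ is the multiplicity space of the skyscraper at $g(\Phi)$ in the $j$th perverse direct image of $\mathrm{IC}_Y$. This holds because the map from costalk to stalk vanishes for every other simple perverse sheaf.

*Proof of Theorem 4.1.* Fix $i$ and take $r$ very large. Let $\mathbb C^\times$ act on $\mathbb C^r$ with weight $-1$. In $X\times\mathbb C^r$, consider the open set of points with a nonzero coordinate of negative weight. Let $Y$ be its geometric quotient. The map
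$$Y\longrightarrow Y_0=(X\times\mathbb C^r)/\!/\mathbb C^\times$$
is projective, and $h=-z$ is relatively ample. The fibre over the image of $(o,0)$ is
$$\Phi=\big((X^-\times\mathbb C^r)\smallsetminus\{(o,0)\}\big)/\mathbb C^\times .$$
All stabilizers are finite, so equivariant cohomology upstairs computes cohomology on $Y$. We obtain maps of Hodge structures
$$\mathsf L^{2l}\longrightarrow H_\Phi^{2l-(r-1)}(Y,\mathrm{IC}_Y).$$
They are surjective: the next term of the long exact sequence is an odd-degree part of the costalk at $(o,0)$, which vanishes by Lemma 3.2.

We compute the intersection pairing between the images of $u\in\mathsf L^{2l}$ and $v\in\mathsf L^{2(r-1-l)}$, for $l\le i$. Since $r$ is large, $v$ comes from the costalk. Its image is therefore supported on
$$\mathbb P^{r-1}=\big(\{o\}\times(\mathbb C^r\smallsetminus0)\big)/\mathbb C^\times .$$
Near this subvariety, $Y$ is a fibre bundle over $\mathbb P^{r-1}$ with fibre $X$. So the pairing is the coefficient of $h^{r-1}$ in $Q_X(u,v)$.

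Put $j=r-1-2i$. The space $\mathsf L^{2(r-1-l)}$ surjects onto $\mathsf L/(z-1)\mathsf L$. The calculation thus identifies $\mathcal S^{-j}$ with $\overline F_i$ and $\mathcal S^{-j-2}$ with $\overline F_{i-1}$. For $u,v\in\mathsf L^{2i}$, the function $Q_X(u,v)$ is a multiple of $z^{2i}=h^{2i}$. Hence
$$\int_Yh^ju\bar v=Q_X(u,v)\big|_{z=1}.$$

A class $u\in\mathcal S^{-j}$ is primitive exactly when $h^{j+1}u$ annihilates $\mathcal S^{-j-2}$, that is, when $u\perp\overline F_{i-1}$. By Lemma 3.2 these classes have type $(p,p)$, where $2p=\dim Y-j=d+2i$. Saito's theorem now gives the result. ∎

## 5. The Hodge filtration

In this section $\lambda$ is any real parameter. Near $(\lambda,1)$, the lattice $\Lambda_\lambda$ agrees with $C$, so its elements can be evaluated as singular vectors in $V\otimes M(\lambda)$.

**Theorem 5.1.** *The space $(V\otimes F_{c+i}I)^G$ is the set of values at $(\lambda,1)$ of the degree $i$ elements of $\Lambda_\lambda$.*

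The assertion about $J$ in Theorem 1.3 then follows from Theorem 2.1(1).

**Example 5.2.** Let $G=\mathrm{SL}_2$ and $\mu=0$, and let $V$ have highest weight $2m$. For a unit vector $v\in V_0$, the vector $u_v$ has simple poles at $y=1,\dots,m$, and
$$Q(v,v)=\prod_{n=1}^m\frac{y+n}{y-n}.$$
The lattice $\Lambda_\lambda$ is generated by $v\prod(y-n\hbar)$, where the product is over the $n\in\{1,\dots,m\}$ with $n\ge\lambda$. The Hodge degree $i$ is the number of these $n$. The norm of the generator at $\lambda$ is
$$\prod_{n<\lambda}\frac{\lambda+n}{\lambda-n}\ \prod_{n\ge\lambda}(\lambda^2-n^2),$$
with $1\le n\le m$ in both products. It vanishes when $V$ does not occur in $J$, and otherwise has sign $(-1)^i$.

### 5.1. Delta functions along a cell

Take an ample line bundle on $\mathcal B$. Let $f$ be its extremal weight section that does not vanish at the $T$-fixed point of $O$, and let $\theta$ be the weight of $f$. The cell $O$ is closed in the affine open set $\mathcal U=\{f\ne0\}$. Its tangent weights are the positive roots with $\langle\theta,\alpha^\vee\rangle>0$.

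As the line bundle varies, $\theta$ runs through the characters in an open Weyl chamber. The closure of this chamber contains $\lambda$.

Consider the module of delta functions along $O$ in $\mathcal U$, with universal twist. Filter it by normal order plus degree in $y$, and let $\mathbb M^O$ be its Rees module. It has an $S$-basis of monomials in the coordinates on $O$, of degree zero, and the normal derivatives, of degree one. Sending highest weight vector to highest weight vector gives a graded map $\mathbb M\to\mathbb M^O$.

Modulo $\hbar$, this map is dual to the moment map from the twisted conormal bundle of $O$ to $y+\mathfrak n$. For regular $y$ the moment map is an isomorphism, because a regular semisimple element lies in exactly one Borel subalgebra of each relative position. Thus (2.3) also applies to $\mathbb M^O$.

**Lemma 5.3.** *Localize at the hyperplane $\langle y,\alpha^\vee\rangle=n\hbar$, with $\alpha>0$ and $n>0$. Then $\mathbb M^O=\mathbb M^\vee$ if $\langle\theta,\alpha^\vee\rangle>0$, and $\mathbb M^O=\mathbb M$ otherwise.*

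*Proof.* Away from $\hbar=0$, the universal properties give $\mathbb M\subseteq\mathbb M^O\subseteq\mathbb M^\vee$. At the given hyperplane $\mathbb M^\vee/\mathbb M$ is simple, so one of the two equalities holds. Let $\mathcal A$ be the set of pairs $(\alpha,n)$ for which $\mathbb M^O=\mathbb M^\vee$.

Consider the determinant of $\mathbb M\to\mathbb M^O$ on the weight space of depth $\beta$. It is not divisible by $\hbar$. Its degree is therefore $\sum_{(\alpha,n)\in\mathcal A}\mathcal P(\beta-n\alpha)$, where $\mathcal P$ is Kostant's partition function. Comparing the degrees of the two monomial bases, its degree is also
$$\sum_{\alpha>0,\ \langle\theta,\alpha^\vee\rangle>0}\ \sum_{n\ge1}\mathcal P(\beta-n\alpha).$$
This holds for all $\beta$, and $n\alpha$ determines $(\alpha,n)$. The two sets of pairs must coincide. ∎

### 5.2. The $V$-filtration

Let $j:\mathcal U\to\mathcal B$ be the inclusion. Let $V^\bullet$ be the Kashiwara–Malgrange filtration on $j_*(\mathcal N|_{\mathcal U}[s]f^s)$, indexed so that $s+\beta$ is nilpotent on $\operatorname{gr}_V^\beta$. Put $\mathcal V=V^{>0}$ and
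$$F_p\mathcal V=\mathcal V\cap j_*\Big(\sum_l F_{p-l}\mathcal N|_{\mathcal U}\,s^lf^s\Big).$$
Then there are exact sequences
$$0\longrightarrow F_{p-1}\mathcal V\xrightarrow{\ s\ }F_p\mathcal V\longrightarrow F_p\mathcal N_!\longrightarrow0 .\tag{5.1}$$

This follows from Saito's axioms [Sai, §3.2]; compare [MP, DY]. To see it, work locally and push $\mathcal N_!$ forward along the graph of $f$, with $s=-\partial_tt$. The module $\mathcal N_!$ is the filtered cokernel of $\partial_t$ on this direct image. The maps $\partial_t:\operatorname{gr}_V^{\beta+1}\to\operatorname{gr}_V^\beta$ are filtered isomorphisms for $\beta<0$, and also for $\beta=0$ because we have a $!$-extension. So we may use $\partial_t:V^{>1}\to V^{>0}$ instead. Finally, $t:V^{>0}\to V^{>1}$ is a filtered isomorphism, and the Hodge filtration on $V^{>0}$ is the intersection displayed above.

The $\mathfrak g$-module $\Gamma(\mathcal B,\mathcal V)$ is contained in the restriction of $\mathbb M^O$ to the line $y=\lambda+s\theta$, $\hbar=1$.

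**Lemma 5.4.** *Localized at $s=s_0$, the module $\Gamma(\mathcal B,\mathcal V)$ is the restriction of $\mathbb M$ if $s_0\in\mathbb R_{\ge0}$, and the restriction of $\mathbb M^O$ otherwise.*

*Proof.* The quotient of $j_*(\mathcal N|_{\mathcal U}[s]f^s)$ by $\mathcal V$ is supported on $s\in\mathbb R_{\ge0}$. This proves the second assertion.

At $s_0\ge0$, the localizations of $\mathcal V$ and $V^{>-s_0}$ agree. The fibre there is $j_!(f^{s_0}\mathcal N|_{\mathcal U})$. Its twist is dominant, so its global sections form $M(\lambda+s_0\theta)$. The fibre of $\Gamma(\mathcal B,\mathcal V)$ injects into this Verma module, and the injection is bijective by comparing weight multiplicities.

By Nakayama's lemma, the localized module is generated by a highest weight vector. At $s_0$ this vector has nonzero restriction to $\mathcal U$, because the intermediate extension has nonzero sections. It is therefore a unit times the generator of $\mathbb M$. ∎

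### 5.3. Proof of Theorem 5.1

Twist the action of $\mathfrak b$ on $\mathcal V$ by minus the weight $\lambda+\mu+s\theta-\rho$. The resulting action integrates to $B$ and preserves $F_p\mathcal V$. Indeed, for $\xi\in\mathfrak n$ the function $(\xi f)/f$ vanishes on $O$. The factor of $s$ produced by differentiating $f^s$ is thus offset by a drop in normal order.

By Theorem 2.1(1), the higher $B$-equivariant cohomology of $V\otimes F_p\mathcal N_!$ vanishes, since it equals $(V\otimes H^{>0}(F_p\mathcal M_!))^G$. Induction on $p$ in (5.1) gives the same vanishing for $V\otimes F_p\mathcal V$.

Let $\mathcal H$ be the $\mathbb C[s]$-module of $B$-invariants in $V\otimes\Gamma(\mathcal B,\mathcal V)$. We conclude that evaluation at $s=0$ maps $F_p\mathcal H$ onto $(V\otimes F_pI)^G$. Since $\theta$ is regular, (2.3) shows that a singular vector lies in $F_{c+i}\mathcal H$ exactly when its coefficient in $V_\mu[s]$ has degree at most $i$.

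We claim that, for suitable $\theta$, the module $\mathcal H$ is the restriction of $\Lambda_\lambda$ to the line. The singular vectors in $V\otimes\mathbb M$, and those in $V\otimes\mathbb M^O$, form subbundles outside a set of codimension two. Choose $\theta$ so that the line meets this set at most at $s=0$. This is possible because the allowed $\theta$ are Zariski dense.

At $s=0$ the singular vectors in $V\otimes\mathbb M$ also form a subbundle, because $(V\otimes I)^G$ has the generic dimension. So, at every point of the line, taking singular vectors commutes with restriction in the module supplied by Lemma 5.4.

Now consider a hyperplane $\langle y,\alpha^\vee\rangle=n$, with $\alpha>0$ and $n>0$, passing through $\lambda+s_0\theta$.

- If $s_0\ge0$, then $n\ge\langle\lambda,\alpha^\vee\rangle$. Here $\Lambda_\lambda=C$, and Lemma 5.4 supplies $\mathbb M$.
- If $s_0<0$ and $\langle\theta,\alpha^\vee\rangle>0$, then $n<\langle\lambda,\alpha^\vee\rangle$. Here $\Lambda_\lambda=C'$ and $\mathbb M^O=\mathbb M^\vee$.
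- If $s_0<0$ and $\langle\theta,\alpha^\vee\rangle<0$, then $\langle\lambda,\alpha^\vee\rangle\le0$. Here $\Lambda_\lambda=C$ and $\mathbb M^O=\mathbb M$.

In each case $\Lambda_\lambda$ agrees along the hyperplane with the singular vectors of the relevant module. Both are reflexive, so they agree near the point. This proves the claim.

By Proposition 3.3, $\Lambda_\lambda$ has a homogeneous basis. It agrees with $C'$ near $(y,\hbar)=(\theta,0)$, so the leading terms of this basis along the line are linearly independent. Hence the elements of $\mathcal H$ of degree at most $i$ are exactly the restrictions of degree $i$ elements of $\Lambda_\lambda$. Evaluating at $s=0$ finishes the proof. ∎

## 6. Graded multiplicities and signatures

For $\pi=I$ or $J$, define the graded multiplicity of $V^*$ by
$$m_V(\pi;q)=\sum_i\dim\,(V\otimes\operatorname{gr}^F_{c+i}\pi)^G\,q^i .$$
It is zero unless $\mu$ is a weight of $V$.

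For rational $\lambda$, use the cocharacter of Section 4. Let $X^{\le0}$ be the part of $X$ in the nonpositive weight spaces of $E$, and let $X^0$ be the fixed locus. The *hyperbolic localization* $\mathcal G$ is the $!$-restriction of $\mathrm{IC}$ to $X^{\le0}$, pushed forward along the projection to $X^0$. By Braden's theorem [Bra], it is a direct sum of shifted simple perverse sheaves.

**Theorem 6.1.** *For every real $\lambda$,*
$$m_V(I;q)=\sum_i\dim H^{2i}_{X^-}(X,\mathrm{IC})\,q^i .$$
*For rational $\lambda$, the coefficient of $q^i$ in $m_V(J;q)$ is the multiplicity of the skyscraper $\mathbb C_o[-2i]$ as a summand of $\mathcal G$.*

**Theorem 6.2.** *If $\lambda$ is rational, the integral of the polarization is $(-1)^i$-definite on $F_{c+i}J\cap(F_{c+i-1}J)^\perp$ for every $i$.*

### 6.1. The group $\mathrm{GL}(n,\mathbb C)$

Suppose $\mu\in\mathbb Z_{\ge0}^n$, and that no two coordinates of $\lambda$ differ by an integer. Then $I=J$ is an irreducible principal series.

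Form $n$ columns, the $a$th having $\mu_a$ boxes with contents $\lambda_a,\lambda_a+1,\dots,\lambda_a+\mu_a-1$. A filling $\tau$ assigns positive integers to the boxes, strictly increasing with content in each column. Let $\operatorname{inv}(\tau)$ count the pairs of boxes $(b,b')$ with
$$0<\operatorname{ct}(b')-\operatorname{ct}(b)<1\quad\text{and}\quad\tau(b)<\tau(b').$$
Then $\mathrm{LLT}_{\lambda,\mu}=\sum_\tau q^{\operatorname{inv}(\tau)}\mathbf z^\tau$ is the vertical-strip LLT polynomial in the form of [HHL]. Every such polynomial arises this way, since the columns can be ordered to make $\lambda+\mu$ dominant.

**Corollary 6.3.** *Let $V(\nu)$ have highest weight $\nu$. For some integer $e$,*
$$\sum_{\nu}m_{V(\nu)}(J;q)\,s_{\nu'}=q^{e}\,\mathrm{LLT}_{\lambda,\mu},$$
*where $\nu$ runs over partitions of $|\mu|$ with at most $n$ parts, and $\nu'$ is the conjugate partition.*

**Example 6.4.** Take $n=3$ and $\mu=(1,1,1)$. This is the spherical principal series, twisted by a character. The multiplicities depend on how many of the three differences $\lambda_a-\lambda_b$, with $a<b$, are less than $1$.

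| differences less than $1$ | $\nu=(1,1,1)$ | $\nu=(2,1)$ | $\nu=(3)$ |
|---|---|---|---|
| 3 | $1$ | $q+q^2$ | $q^3$ |
| 2 | $1$ | $2q$ | $q^2$ |
| 1 | $1$ | $1+q$ | $q$ |
| 0 | $1$ | $2$ | $1$ |

The first row consists of Kostant's generalized exponents.

### 6.2. Proof of Theorem 6.1

By Theorem 5.1 and Proposition 3.3, $m_V(I;q)$ records the degrees of a homogeneous basis of $\mathsf H_\lambda$. Since this module is free, these are the degrees of ordinary cohomology with supports. This proves the first formula.

For rational $\lambda$, the same results and Theorem 2.1(1) identify $(V\otimes J)^G$ with $\overline{\mathsf L}$. They identify its Hodge filtration with $\overline F_\bullet$, shifted by $c$. Here we use that $Q$ and $Q_X$ have the same radical, because $\Theta$ is invertible and $\Xi(\lambda,1)\ne0$.

By base change, $\mathsf L$ is the equivariant costalk of $\mathcal G$ at $o$. After inverting $z$, the equivariant stalk of $\mathcal G$ is that of $\mathrm{IC}$. So the radical is the kernel of the map from the costalk of $\mathcal G$ to its stalk. This map is an isomorphism on the skyscraper summands and zero on the others, which proves the second formula. ∎

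### 6.3. Proof of Theorem 6.2

We first determine the sign of $\Theta$, which does not depend on $\lambda$. Take $\lambda_0$ to be a large multiple of a regular dominant character. Then $\Lambda_{\lambda_0}=C'$, so $\mathsf H_{\lambda_0}$ is generated in degree zero. In a homogeneous basis of it, $\Theta$ is a constant matrix.

At $\lambda_0$, the form $Q$ is positive definite by (2.4). The form $Q_X$ is therefore nondegenerate there, and it is $(-1)^{d/2}$-definite by Theorem 4.1. It follows from Proposition 3.3 that $\Theta$ is diagonalizable, with constant real eigenvalues of sign $(-1)^{d/2}$.

Return to the given $\lambda$. The eigenspaces of $\Theta$ split $\mathsf H_\lambda$ as a graded module, and they are orthogonal for both forms. They therefore split $\overline{\mathsf L}$ compatibly with $\overline F_\bullet$. On each eigenspace, Proposition 3.3 shows that $Q$ is a positive multiple of $(-1)^{d/2}Q_X$. By Theorems 4.1 and 5.1, the Shapovalov form on $(V\otimes J)^G$ is $(-1)^i$-definite on $F_{c+i}\cap F_{c+i-1}^\perp$.

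By Lemma 2.2, the integral of the polarization is a real multiple of the Shapovalov form, independent of $V$. The minimal $K$-type lies in $F_c$, where we have just shown the Shapovalov form to be positive. By Theorem 2.1(2), the multiple is positive. Distinct $K$-types are orthogonal, so the theorem follows. ∎

### 6.4. Proof of Corollary 6.3

The coefficient of $\mathbf z^m$ in $s_{\nu'}$ is the multiplicity of $V(\nu)$ in $V=\bigotimes_j\bigwedge^{m_j}\mathbb C^n$. So we must compute $m_V(J;q)$ for this $V$.

The sheaf $\mathrm{IC}_V$ is the direct image of the constant perverse sheaf on a smooth convolution variety, of dimension $D=\sum_jm_j(n-m_j)$. Its fixed points over $t^\mu$ are the sequences of subsets $I_j\subset\{1,\dots,n\}$, with $|I_j|=m_j$, whose indicator vectors sum to $\mu$. These are the fillings $\tau$ of weight $m$: column $a$ contains $j$ when $a\in I_j$.

Let $x^{(j)}$ be $\lambda$ plus the indicator vectors of $I_1,\dots,I_{j-1}$. The tangent weights at the fixed point, evaluated at $(\lambda,1)$, are $x^{(j)}_b-x^{(j)}_a$ for $a\in I_j$ and $b\notin I_j$.

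Use Theorem 6.1 and the cell decomposition from the proof of Lemma 3.2. Up to a shift depending only on $(\lambda,\mu)$, this fixed point contributes $q$ to the power
$$\#\{\text{positive weights}\}-\frac D2
=\#\{(j,a,b):a\in I_j,\ x^{(j)}_a<x^{(j)}_b\}-\frac{(n-1)|\mu|}2 .$$

The number $x^{(j)}_a$ is the content of the box containing $j$ in column $a$. Suppose column $b$ has a box with content in $(x_a^{(j)}-1,x_a^{(j)})$. Then $x^{(j)}_a<x^{(j)}_b$ holds exactly when that box has entry less than $j$. If there is no such box, the truth of the inequality depends only on the chosen box and on column $b$, and not on the filling. The exponent is therefore $\operatorname{inv}(\tau)$ plus a constant. ∎
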